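\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\noindent {\em Proof.}}{\hfill $\Box$\medskip}
\numberwithin{thm}{section} \numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A regularity result for area-preserving maps\\ of least energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the Lagrangian mean curvature flow to prove that area-preserving maps minimizing the relaxed Dirichlet energy are real analytic in the interior. In particular, the equations of planar incompressible neo-Hookean elasticity have a classical solution for arbitrarily large smooth boundary displacements.
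\end{abstract}

\section{Introduction}

Let $\Omega$ be a planar domain and let $f:\Omega\to\R^2$ be an area-preserving map, so that its graph is a Lagrangian surface in $\R^2\times\R^2$. Its energy is $E(f)=\frac12\int_\Omega|Df|^2$. A smooth critical point of $E$ among area-preserving maps satisfies
\begin{equation}\label{EL}
\Delta f=(\cof Df)\nabla p,\qquad \det Df=1,
\end{equation}
for some function $p$, the pressure. This is the equilibrium system of an incompressible neo-Hookean body in plane strain.

Between closed surfaces of equal constant curvature, canonical area-preserving maps are well understood. Schoen \cite{sc} constructed maps with minimal graph. Wang \cite{w1,w2} showed that the mean curvature flow carries every area-preserving diffeomorphism smoothly to such a map; see also Smoczyk \cite{sm}, and \cite{mw,lw} for higher dimensions. On a domain, the minimal graph condition allows one to prescribe the image \cite{wo,bw}, but not the boundary values. The Dirichlet problem calls for a constrained minimization, and $E$ is the basic energy for it.

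Minimizers of $E$ exist in Sobolev classes by the work of Ball \cite{b1}. Their regularity is a long-standing problem \cite{b2}, and the known results assume some regularity at the outset. Bauman, Owen and Phillips \cite{bop} obtained smoothness from $W^{2,r}$ regularity with $r>2$. Evans and Gariepy \cite{eg} proved partial regularity for Lipschitz minimizers that satisfy a nondegeneracy condition. Other conditional results are in \cite{ck,ka}. To our knowledge, it was not known whether (\ref{EL}) has any classical solution for general boundary values. We show that it does.

\begin{thm}\label{T1}
Let $\Omega\subset\R^2$ be a bounded simply connected domain with smooth boundary, and let $f_0:\overline\Omega\to\R^2$ be a smooth embedding with $\det Df_0=1$. There is a homeomorphism $f:\overline\Omega\to f_0(\overline\Omega)$ in $W^{1,2}$, equal to $f_0$ on $\partial\Omega$, which is real analytic in $\Omega$ and solves (\ref{EL}) there with a real analytic pressure. It satisfies $E(f)\le E(g)$ for every smooth area-preserving embedding $g$ of $\overline\Omega$ with the same boundary values.
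\end{thm}

This follows from a regularity theorem. It is convenient to place $\Omega$ inside a flat torus $T$. Let $\D$ be the group of smooth diffeomorphisms of $T$ with Jacobian $1$. The relaxed energy of a continuous map $f:T\to T$ is
\[
\overline E(f)=\inf\Big\{\liminf_{j\to\infty}E(f_j):\ f_j\in\D,\ f_j\to f\text{ uniformly}\Big\}.
\]
We say that $f$ is {\em minimizing} in an open set $\Omega\subset T$ if $\overline E(f)$ is finite and $\overline E(f)\le\overline E(g)$ whenever $g=f$ on $T\setminus\Omega$.

\begin{thm}\label{T2}
If $f$ is minimizing in $\Omega$, then $f$ is a real analytic diffeomorphism of $\Omega$ onto its image, and it solves (\ref{EL}) with a real analytic pressure.
\end{thm}

We also obtain an a priori estimate for all injective solutions. It gives an analogue of Ni's Bernstein theorem \cite{ni} for minimal area-preserving maps.

\begin{thm}\label{T3}
There is a universal constant $C$ such that every smooth injective solution of (\ref{EL}) in the unit disc satisfies
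\[
\sup_{B_{1/2}}|Df|\le\exp\Big(C\int_{B_1}|Df|^2\Big).
\]
A smooth injective solution on $\R^2$ with $\int_{B_R}|Df|^2=O(R^2)$ is affine.
\end{thm}

The growth condition is needed, as $f(x)=(x_1+x_2^2,x_2)$ shows.

The proofs rest on a pointwise identity (Lemma \ref{point}). It shows that the mean curvature flow, although it is the gradient flow of area, decreases $E$ at a rate that controls all second derivatives of $f$. Running the flow briefly therefore makes a minimizing sequence compact. This way of using an auxiliary flow is the flow interchange method of \cite{mms}. The remaining ingredients are a weighted form of Wente's inequality, which we prove by the level set method of \cite{bg}, and maximum principles for $p$ and $\frac12|Df|^2-p$, which go back to \cite{bop}. We apply one of these on circles in the domain and the other on circles in the target. A similar selection of circles is used for scalar equations in \cite{bs}.

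Two questions are left open. We prove only continuity at the boundary. We also do not know whether $\overline E=E$ on all area-preserving $W^{1,2}$ homeomorphisms. Theorem \ref{T2} does apply to any minimizer of $E$ in that larger class which is a $W^{1,2}$ limit of elements of $\D$, since such a map is minimizing in our sense.

\section{Background material}

We identify one-forms with vector fields, and two-forms with functions. Rotation by $\pi/2$ is denoted by $J$, and $*$ is the Hodge star. For a map with $\det Df=1$ we write
\[
W=\tfrac12|Df|^2\ge1,\qquad \theta=\arg f_z .
\]
Since $|f_z|\ge1$, the form $d\theta$ is well defined and closed. Since $|(Df)^{-1}|=|Df|$, we have $E(f^{-1})=E(f)$.

We use the following case of the theorem of Wang \cite{w1,w2}: {\em the mean curvature flow in $T\times T$ that starts from the graph of an element of $\D$ exists smoothly for all time, and consists of graphs of maps $f_t\in\D$.}

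The graphs are Lagrangian for $\omega'=\omega_1-\omega_2$, and $z,\bar w$ are holomorphic coordinates on the product. On the graph of $f$ the form $dz\wedge d\bar w$ restricts to $\overline{f_z}\,dz\wedge d\bar z$. The Lagrangian angle is thus $-\theta$ up to a constant, and the mean curvature vector satisfies $\omega'(H,\cdot)=d\theta$ along the graph. The vector $(0,\partial_tf)$ differs from $H$ by a tangent vector, so the flow is
\begin{equation}\label{flow}
\partial_tf=Df\,J\nabla\theta .
\end{equation}

The energy controls the continuity of a map and of its inverse.

\begin{lem}\label{cont}
(a) A subset of $\D$ with bounded energy is equicontinuous, and so is its set of inverses.

(b) Let $f$ be a smooth area-preserving embedding of $\overline B_\delta(x_0)$ into $\R^2$ with $\int W\le E_0$. Then $f(B_\delta(x_0))$ contains the disc about $f(x_0)$ of radius $\frac\delta2\exp(-16\pi E_0/\delta^2)$.
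\end{lem}

\begin{proof}
(a) Lift $f$ to $\R^2$ and let $R$ be the injectivity radius of $T$. For $r<t<R$, the diameter $\ell$ of $f(B_r)$ is at most half the length of $f(\partial B_t)$. Hence $\ell^2\le\pi t\int_{\partial B_t}W$, and integration gives $\ell^2\log(R/r)\le\pi E(f)$. The same applies to $f^{-1}$.

(b) Let $d$ be the largest radius of a disc about $y_0=f(x_0)$ contained in $f(B_\delta(x_0))$, and put $u=|f-y_0|$. The preimage of some radius of this disc joins $x_0$ to $\partial B_\delta(x_0)$. So every circle $\partial B_r(x_0)$ with $r<\delta$ contains a point where $u\le d$.

Let $d<t<\delta/2$. The set $\{u<t\}$ has area at most $\pi t^2$, so the radii of the circles it contains form a set of measure at most $\delta/2$. All other circles meet $\{u=t\}$, which therefore has length at least $\delta/2$. This gives
\[
\frac{\delta^2}{4}\le2\pi t\int_{\partial B_t(y_0)\cap f(B_\delta(x_0))}|Df^{-1}|^2 .
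\]
Dividing by $t$ and integrating, we get $\frac{\delta^2}4\log\frac{\delta}{2d}\le4\pi E_0$.
\end{proof}

By (a), every map with $\overline E(f)<\infty$ is a measure-preserving homeomorphism in $W^{1,2}$, and $E(f)\le\overline E(f)$. Equality holds on $\D$. Moreover $\overline E$ is lower semicontinuous, with compact sublevel sets, in the uniform topology.

Besides the $L^q$ and Schauder theory of scalar equations, we need three standard facts.

{\em Ne\v cas' inequality} \cite{ne}. If $\nabla p=\dv M+X$ on a disc of radius $\delta$ and $p$ has mean zero, then $\|p\|_{2}\le C(\|M\|_2+\delta\|X\|_2)$.

{\em Stampacchia's lemma} \cite{ks}. Let $m\ge0$ be nonincreasing and $\kappa>1$. If $k^2m(l+k)\le Km(l)^\kappa$ for all $l\ge l_0$ and $k>0$, then $m(l_0+d)=0$ for $d^2=4^{\kappa/(\kappa-1)}Km(l_0)^{\kappa-1}$.

{\em Gehring's lemma} \cite{gi}. If $0\le\phi\in L^2$ satisfies $\int_{B_r}\phi^2\le Kr^{-1}(\int_{B_{2r}}\phi^{4/3})^{3/2}$ for all discs $B_{2r}$ in a domain, then $\phi\in L^q_{loc}$ for some $q=q(K)>2$, with an estimate.

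\section{A monotonicity lemma}

For a map with $\det Df=1$, define the one-forms
\[
\rho=\langle\Delta f,df\rangle,\qquad Y=dW-\rho,\qquad
\xi=\tfrac12\big(\langle\partial_1f,d\partial_2f\rangle-\langle\partial_2f,d\partial_1f\rangle\big).
\]
The first equation in (\ref{EL}) says that $\rho=dp$. Direct differentiation gives
\begin{equation}\label{basic}
Y=2*\xi,\qquad \rho=\dv(Df^TDf)-\nabla W,\qquad d\xi=\sum_kd\partial_1f^k\wedge d\partial_2f^k .
\end{equation}
Define $s\ge0$ by $W=\cosh2s$, and put
\begin{equation}\label{Q}
Q=d\theta\wedge\rho-d\xi,\qquad
\Psi_1=\sqrt{2/W}\,e^{-i\theta}f_{\bar z},\qquad \Psi_2=W^{-1/2}e^{i\theta}.
\end{equation}

\begin{lem}\label{point}
Let $f$ be any smooth map with $\det Df=1$. With a universal constant $C$,
\begin{gather}
|ds|^2+|d\theta|^2+\frac{|Y|^2+|D^2f|^2}{W}+W\big(|d\Psi_1|^2+|d\Psi_2|^2\big)\le CQ,\label{coer}\\
\frac{\xi}{W}=\tfrac12\im(\overline\Psi_1d\Psi_1)-\im(\overline\Psi_2d\Psi_2),\label{jac}\\
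\dv\frac YW\ge-\frac{|Y|^2}{2W^2},\label{sub}
\end{gather}
where the bound for the Lipschitz function $s$ holds almost everywhere. If $h$ is a local inverse of $f$, then
\begin{equation}\label{inv}
W_h\circ f=W,\qquad Q_h\circ f=Q,\qquad f^*Y_h=\rho .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{basic}), $\dv(Y/W)=-2\,d(\xi/W)$. So all quantities other than $ds$ are continuous functions of the two-jet of $f$. The two-jets compatible with $\det Df=1$ form a vector bundle over $SL(2,\R)$, and $ds=0$ almost everywhere on $\{s=0\}$. It therefore suffices to consider points where $s>0$.

Near such a point write
\[
df=e^sv_1u^1+e^{-s}v_2u^2 .
\]
Here $u_1,u_2$ is the standard frame rotated by an angle $\alpha$, with dual coframe $u^1,u^2$, and $v_1,v_2$ is the standard frame rotated by an angle $\beta$. Then
\[
f_z=e^{i(\beta-\alpha)}\cosh s,\quad f_{\bar z}=e^{i(\alpha+\beta)}\sinh s,\quad
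\theta=\beta-\alpha,\quad \xi=W\,d\alpha-d\beta .
\]
Subscripts will denote components in the frame $u_1,u_2$. Put
\[
\sigma=\sinh 2s,\qquad a=(\alpha_1,\alpha_2),\qquad b=(e^{-s}\beta_1,e^s\beta_2).
\]
We have $du^1=d\alpha\wedge u^2$, $du^2=-d\alpha\wedge u^1$, $dv_1=v_2\,d\beta$ and $dv_2=-v_1\,d\beta$. The identity $d(df)=0$ thus gives the first line below. The other lines follow from the definitions and from $\rho=2\sigma\,ds-2*\xi$:
\begin{align*}
s_1&=a_2-e^sb_2, & s_2&=a_1-e^{-s}b_1,\\
\theta_1&=e^sb_1-a_1, & \theta_2&=e^{-s}b_2-a_2,\\
\xi_1&=Wa_1-e^sb_1, & \xi_2&=Wa_2-e^{-s}b_2,\\
\rho_1&=2e^{2s}a_2-2We^sb_2, & \rho_2&=2We^{-s}b_1-2e^{-2s}a_1 .
\end{align*}
Therefore
\begin{align*}
d\theta\wedge\rho&=2W|b|^2+2e^{-2s}a_1^2+2e^{2s}a_2^2-2(1+W)(e^{-s}a_1b_1+e^sa_2b_2),\\
d\xi&=dW\wedge d\alpha=2\sigma\big(a_2^2-a_1^2+e^{-s}a_1b_1-e^sa_2b_2\big).
\end{align*}
Subtracting, and using $W\pm\sigma=e^{\pm2s}$, we obtain
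\begin{equation}\label{Qform}
\begin{split}
Q&=2W(|a|^2+|b|^2)-4\cosh s\ a\cdot b\\
&=2(\cosh2s-\cosh s)(|a|^2+|b|^2)+2\cosh s\,|a-b|^2\\
&\ge2\sinh^2\!s\,(|a|^2+|b|^2)+2|a-b|^2 .
\end{split}
\end{equation}

Since $|e^{\pm s}-1|\le2\sinh s$, this bounds $|ds|$ and $|d\theta|$ by $C\sqrt Q$. It also bounds $\sinh s\,|d\alpha|$. The rest of (\ref{coer}), and (\ref{jac}), now follow from
\begin{gather*}
\xi=2\sinh^2\!s\,d\alpha-d\theta,\qquad f_z=e^{i\theta}\cosh s,\qquad f_{\bar z}=e^{i(2\alpha+\theta)}\sinh s,\\
\Psi_1=\sqrt{2/W}\,e^{2i\alpha}\sinh s,\qquad \frac{d|\Psi_1|}{ds}=\frac{\sqrt2\cosh s}{W^{3/2}},\qquad\Big|\frac{d|\Psi_2|}{ds}\Big|\le W^{-1/2}.
\end{gather*}

For (\ref{sub}), note that $Ws_1=\xi_2-e^s\sigma b_2$ and $Ws_2=\xi_1+e^{-s}\sigma b_1$. Completing the square,
\[
d\Big(\frac\xi W\Big)=\frac{dW\wedge d\beta}{W^2}
=\frac{2\sigma}{W^3}\big(e^{-s}\xi_2b_2-e^s\xi_1b_1-\sigma|b|^2\big)
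\le\frac{e^{2s}|\xi|^2}{2W^3}\le\frac{|\xi|^2}{W^2}.
\]

Finally, passing to $h$ keeps $s$ and replaces $(\alpha,\beta)$ by $(\beta+\frac\pi2,\alpha+\frac\pi2)$. It replaces $a,b$ by $(b_2,-b_1),(a_2,-a_1)$, so $Q$ is unchanged. Also $f^*\xi_h=W\,d\beta-d\alpha$. The Hodge star of the target sends $u^1$ to $e^{-2s}u^2$ and $u^2$ to $-e^{2s}u^1$. Comparison with the formulas for $\rho_1,\rho_2$ gives $f^*Y_h=\rho$.
\end{proof}

Since (\ref{coer}) and (\ref{inv}) are statements about two-jets, they also hold almost everywhere for the Sobolev maps considered below.

\begin{lem}\label{mono}
Along the mean curvature flow in $\D$,
\[
\frac d{dt}E(f_t)=-\int_TQ .
\]
\end{lem}

\begin{proof}
By (\ref{flow}), $\frac d{dt}E=-\int\langle\Delta f,Df\,J\nabla\theta\rangle=-\int d\theta\wedge\rho$. This differs from $-\int Q$ by the integral of the exact form $d\xi$.
\end{proof}

We remark that the function $\eta$ of \cite{w2} equals $1/\cosh s$, and that $E$ is the integral of $1/\eta$ over the graph, up to an additive constant. That $E$ decreases can thus also be read from the evolution equation of $\eta$. What we need in addition is the pointwise form (\ref{Q}), which can be localized.

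\section{Interior estimates}

We allow a smooth potential $\Phi(x,y)$ and consider the equation
\begin{equation}\label{ELF}
\rho=dp+\Phi_y\cdot df,\qquad\det Df=1,
\end{equation}
where $\Phi$ and its derivatives are evaluated at $(x,f(x))$. If $f$ has inverse $h$, put
\[
U=W-p-\Phi(x,f),\qquad V=p\circ h .
\]
By (\ref{inv}), equation (\ref{ELF}) takes the symmetric form
\begin{equation}\label{UV}
Y=dU+\Phi_x\cdot dx,\qquad Y_h=dV+\Phi_y\cdot dy,\qquad W=U+V\circ f+\Phi .
\end{equation}
We first treat solutions whose gradient is already bounded.

\begin{lem}\label{reg}
Let $f\in W^{1,\infty}\cap W^{2,2}$ and $p\in W^{1,2}$ solve (\ref{ELF}) on $B_\delta$, where $\delta\le1$. Suppose $|\nabla\Phi|\le\mu$ and $p$ has mean zero. Then
\begin{equation}\label{cacc}
\int_{B_\delta}p^2+\delta^2\int_{B_{\delta/2}}Q\le C(1+\mu^2)\int_{B_\delta}W^2 .
\end{equation}
Moreover $f$ and $p$ are smooth. On compact subsets their derivatives are bounded in terms of $\delta$, $\sup W$ and the derivatives of $\Phi$. If $\Phi=0$, they are real analytic.
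\end{lem}

\begin{proof}
The bound on $p$ follows from (\ref{basic}) and Ne\v cas' inequality. For a cutoff function $\chi$, integration by parts in (\ref{Q}) gives
\begin{equation}\label{parts}
\int\chi^2Q=\int d(\chi^2)\wedge(p\,d\theta+\xi)+\int\chi^2d\theta\wedge(\Phi_y\cdot df).
\end{equation}
Since $|d\theta|^2\le CQ$ and $|\xi|^2\le CWQ$, Young's inequality yields (\ref{cacc}).

From now on constants may depend on $\sup W$ and $\Phi$. Put $\phi=1+|D^2f|$, so that $|\nabla p|\le C\phi$. Take $\chi$ adapted to a pair of discs $B_r\subset B_{2r}$. In (\ref{parts}) we may replace $p$ by $p-\bar p$, and $\xi$ by $\langle\partial_1f-\overline{\partial_1f},d\partial_2f\rangle$, where bars denote averages over $B_{2r}$. The Sobolev--Poincar\'e inequality from $W^{1,4/3}$ to $L^4$ and (\ref{coer}) then give
\[
\int_{B_r}\phi^2\le Cr^{-1}\Big(\int_{B_{2r}}\phi^{4/3}\Big)^{3/2}.
\]
By Gehring's lemma, $f\in W^{2,q}_{loc}$ for some $q>2$.

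Every $W^{2,2}$ map satisfies, in the sense of distributions,
\[
\Delta\det Df=\dv\big((\cof Df)^T\Delta f\big)+2\sum_k\det D\partial_kf .
\]
With $G=(Df^TDf)^{-1}$ we thus have the system
\begin{equation}\label{sys}
\begin{split}
\dv(G\nabla p)&=-2\sum_k\det D\partial_kf-\dv\big((Df)^{-1}\Phi_y\big),\\
\Delta f&=(\cof Df)\nabla p+\Phi_y .
\end{split}
\end{equation}
Suppose $f\in W^{2,q}_{loc}$ with $2<q<4$. Then $G$ is H\"older continuous and the first right hand side is in $L^{q/2}_{loc}$. Hence $\nabla p\in L^{q'}_{loc}$ with $\frac1{q'}=\frac2q-\frac12$, and the second equation gives $f\in W^{2,q'}_{loc}$. Each step doubles $\frac12-\frac1q$, so we reach some $q>4$ after finitely many steps. Then $\nabla p$ and $D^2f$ are H\"older continuous, and Schauder estimates, applied to the two equations in turn, give all higher bounds.

When $\Phi=0$, (\ref{sys}) is an analytic second order system. The principal symbol of its linearization is triangular with elliptic diagonal entries. Its smooth solutions are therefore analytic by Morrey's theorem \cite{mo}.
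\end{proof}

Next is the maximum principle.

\begin{lem}\label{max}
Let $f$ be smooth on a closed disc $B$, with $\det Df=1$ and $W\le\Lambda$. Suppose $Y=dU+\gamma$, where $|\gamma|\le\mu$ and $\mu^2\int_BW\le1$. Then
\[
\max_BU\le\max_{\partial B}U+4\sqrt\Lambda .
\]
\end{lem}

\begin{proof}
For $l\ge\max_{\partial B}U$, let $S_l=\{U>l\}$ and $v=e^{U-l}$. Test (\ref{sub}) with $(v^2-1)_+$ and use $W\ge1$ to get
\[
\int_{S_l}\frac{2v^2}W\nabla U\cdot(\nabla U+\gamma)\le\int_{S_l}\frac{v^2}{2W}|\nabla U+\gamma|^2 .
\]
This implies $\int_{S_l}W^{-1}|\nabla v|^2\le\mu^2\int_{S_l}v^2$. Put $I=\int_{S_l}(v-1)^2$ and $\kappa=\mu^2\int_{S_l}W\le1$. By the Sobolev and Cauchy--Schwarz inequalities,
\[
I\le\frac14\Big(\int_{S_l}|\nabla v|\Big)^2\le\frac\kappa4\int_{S_l}v^2\le\frac\kappa2(I+|S_l|).
\]
So $I\le\kappa|S_l|$. As $v-1\ge U-l$, we obtain $k^2|S_{l+k}|\le\mu^2\Lambda|S_l|^2$ for $k>0$. Now apply Stampacchia's lemma and $\mu^2|B|\le1$.
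\end{proof}

\begin{lem}\label{grad}
Let $f:B_1\to\R^2$ be a smooth injective solution of (\ref{ELF}). Suppose $\int_{B_1}W\le E_0$, $|\nabla\Phi|\le\mu$ and $\mu^2E_0\le1$. Then $W\le e^{CE_0}$ on $B_{1/2}$, with $C$ universal.
\end{lem}

\begin{proof}
Note that $E_0\ge\pi$, so $\mu\le1$. We first claim that, whenever $\overline B_\delta(x_0)\subset B_1$,
\begin{equation}\label{claim}
W(x_0)\le\sqrt\Lambda\,\exp(C_1E_0/\delta^2),\qquad\Lambda=\max_{\overline B_\delta(x_0)}W,
\end{equation}
with $C_1$ universal. In the proof of the claim, $\lesssim$ means an inequality up to a factor $C(E_0/\delta^2)^C$, and discs in the domain are centered at $x_0$.

Normalize $p$ to have mean zero on $B_\delta$, and $\Phi$ to vanish at $(x_0,f(x_0))$. Then $|\Phi(x,f)|\le C\sqrt\Lambda$ on $B_\delta$. Since $\int_{B_\delta}W^2\le\Lambda E_0$, (\ref{cacc}) gives
\[
\int_{B_\delta}\big(|U|+|p|\big)\lesssim\sqrt\Lambda,\qquad
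\int_{B_{\delta/2}}\sqrt{WQ}\le\Big(E_0\int_{B_{\delta/2}}Q\Big)^{1/2}\lesssim\sqrt\Lambda .
\]
Apply (\ref{coer}) to both $f$ and $h$. By (\ref{inv}) and (\ref{UV}), and because $f$ preserves area,
\begin{equation}\label{W11}
\int_{B_{\delta/2}}\big(|U|+|\nabla U|\big)\,dx+\int_{f(B_{\delta/2})}\big(|V|+|\nabla V|\big)\,dy\lesssim\sqrt\Lambda .
\end{equation}

For any smooth function $\phi$ on a disc $B_r$, averaging over radii gives a concentric circle on which
\[
|\phi|\le Cr^{-2}\int_{B_r}|\phi|+Cr^{-1}\int_{B_r}|\nabla\phi| .
\]
Apply this to $U$ on $B_{\delta/2}$. Then (\ref{W11}) and Lemma \ref{max} give $U(x_0)\lesssim\sqrt\Lambda$.

By Lemma \ref{cont}(b), $f(B_{\delta/2})$ contains the disc about $f(x_0)$ of radius $d=\frac\delta4\exp(-64\pi E_0/\delta^2)$. The same argument on this disc, with Lemma \ref{max} applied to $h$, gives $V(f(x_0))\lesssim d^{-2}\sqrt\Lambda$. Adding the two bounds proves (\ref{claim}), by (\ref{UV}).

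Now let $x_0\in B_{1/2}$ and suppose $\log W(x_0)\ge24^2\cdot4C_1E_0$. Given $x_j$, define $\delta_j$ by
\[
\delta_j^2=\frac{4C_1E_0}{\log W(x_j)} .
\]
By (\ref{claim}) there is $x_{j+1}\in\overline B_{\delta_j}(x_j)$ with $W(x_{j+1})\ge W(x_j)^{3/2}$. Then $\delta_{j+1}\le\sqrt{2/3}\,\delta_j$, so $\sum\delta_j\le6\delta_0\le\frac14$. All these discs lie in $\overline B_{3/4}$, so the construction continues indefinitely and $W(x_j)\to\infty$. This is impossible for a smooth map.
\end{proof}

\section{Smooth minimizers on the torus}

We now use the flow to produce solutions. The next lemma passes from a bound on $\int Q$ to a bound on the gradient.

\begin{lem}\label{bdd}
Let $g_j\in\D$ satisfy $\int_T(W_j+Q_j)\le K$. A subsequence converges to a homeomorphism $g$ uniformly, strongly in $W^{1,q}$ for all $q<\infty$, and weakly in $W^{2,r}$ for all $r<2$. The inverses converge in the same way, and $W^{-1/2}D^2g\in L^2$.

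If in addition the limit satisfies $Y=dU+\gamma$ with $\gamma$ continuous, then $U$ is bounded.
\end{lem}

\begin{proof}
Constants here may depend on $K$, $T$ and $\sup|\gamma|$. By (\ref{coer}), $s_j$ is bounded in $W^{1,2}$. Trudinger's inequality then bounds $W_j=\cosh2s_j$ in every $L^q$. Also $W_j^{-1/2}D^2g_j$ and $W_j^{-1/2}Y_j$ are bounded in $L^2$. By (\ref{inv}) the inverses satisfy the same bounds. Together with Lemma \ref{cont}(a), this proves the first part. It also shows that $Y_j\rightharpoonup Y$ in $L^{3/2}$, and that $s\in W^{1,2}$ and $W^{-1/2}Y\in L^2$ in the limit.

For the second part we approximate $U$ by uniformly bounded smooth functions. Choose smooth $\gamma_j\to\gamma$ uniformly, and let $U_j'$ and $U_j''$ be the smooth solutions on $T$, with mean zero, of
\[
\dv\frac{\nabla U_j'}{W_j}=\dv\frac{Y_j}{W_j},\qquad\dv\frac{\nabla U_j''+\gamma_j}{W_j}=0 .
\]
Testing each equation with its solution bounds $W_j^{-1/2}\nabla U_j'$ and $W_j^{-1/2}\nabla U_j''$ in $L^2$. We drop the index $j$ while we estimate the oscillations.

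Let $\Gamma_t=\{U'=t\}$ be a nonempty regular level set, and $F=\int_{\Gamma_t}W^{-1}|\nabla U'|>0$. On any closed curve, $|\oint\im(\overline\Psi d\Psi)|\le(\oint|d\Psi|)^2$. Stokes' theorem on $\{U'>t\}$ and (\ref{jac}) therefore give
\[
F=2\int_{\Gamma_t}\frac\xi W\le2\sum_{k=1}^2\Big(\int_{\Gamma_t}|d\Psi_k|\Big)^2
\le2F\int_{\Gamma_t}\frac{W(|d\Psi_1|^2+|d\Psi_2|^2)}{|\nabla U'|}.
\]
Cancel $F$ and integrate over the range of $U'$. By Sard's theorem, the coarea formula and (\ref{coer}),
\[
\osc U'\le C\int_TQ .
\]

For $U''$, let $l$ be at least its median and put $S_l=\{U''>l\}$. Testing with $(U''-l)_+$ gives $\int_{S_l}W^{-1}|\nabla U''|^2\le C|S_l|$. By the Sobolev inequality on $T$,
\[
k^2|S_{l+k}|\le C\Big(\int_{S_l}|\nabla U''|\Big)^2\le C|S_l|\int_{S_l}W\le C|S_l|^{3/2}.
\]
Stampacchia's lemma, applied to $\pm U''$, bounds $\osc U''$.

A subsequence of $U_j'+U_j''$ thus converges weakly in $W^{1,3/2}$ to a bounded function $U_\infty$ with $W^{-1/2}\nabla U_\infty\in L^2$. Put $Z=U-U_\infty$. Passing to the limit in the equations shows that $X=W^{-1}\nabla Z$ is divergence free. Moreover $W^{1/2}X\in L^2$.

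Let $\zeta_N$ be the piecewise linear function that equals $1$ on $[0,N]$ and $0$ on $[N+1,\infty)$. Since $W$ is bounded where $\zeta_N(s)\neq0$, the function $\zeta_N(s)\arctan Z$ is in $W^{1,2}$. Its gradient is therefore orthogonal to $X$, and
\[
\int_T\frac{\zeta_N(s)|\nabla Z|^2}{W(1+Z^2)}\le\frac\pi2\int_{\{s>N\}}|\nabla s||X|\longrightarrow0\qquad(N\to\infty).
\]
Hence $Z$ is constant and $U$ is bounded.
\end{proof}

\begin{thm}\label{torus}
For every $\Phi\in C^\infty(T\times T)$, the functional
\[
\E(g)=E(g)+\int_T\Phi(x,g(x))\,dx
\]
attains its infimum on $\D$, at a smooth solution of (\ref{ELF}).
\end{thm}

\begin{proof}
Let $m=\inf_\D\E$. Start the mean curvature flow from a map with $\E<m+1/j$. By Wang's theorem the flow stays in $\D$, so $\E\ge m$ along it. There is thus a first time in $[0,1/j]$ at which $\frac d{dt}\E\ge-1$. Let $g_j$ be the map at that time. Then $\E(g_j)<m+1/j$, and $\int W_j$ is bounded. By Lemma \ref{mono}, (\ref{flow}) and (\ref{coer}),
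\[
-1\le-\int Q_j+\sup|\Phi_y|\int|Dg_j||d\theta_j|\le-\int Q_j+C\Big(\int Q_j\Big)^{1/2}.
\]
So $\int Q_j$ is bounded. Let $g$ be a limit given by Lemma \ref{bdd}, and $h=g^{-1}$.

Strong convergence gives $\E(g)=m$, and $\E(g\circ\phi)\ge m$ for every $\phi\in\D$. Differentiate along the flow of a smooth divergence free field $w$ on $T$. By a change of variables and (\ref{basic}),
\[
0=\int Dg^TDg:Dw+\Phi_y\cdot Dg\,w=-\int(\rho-\Phi_y\cdot dg)(w).
\]
By de Rham's theorem, $g$ satisfies (\ref{ELF}) with a function $p$ that lies in $W^{1,r}(T)$ for all $r<2$.

The maps $g$ and $h$ preserve measure and lie in every $W^{1,q}$. By mollification and H\"older's inequality, the chain rule is valid for their compositions with $W^{1,3/2}$ functions, in particular with $p$ and $Dh$. The two-jets of $g$ and $h$ are therefore related almost everywhere as for smooth maps, and (\ref{UV}) holds.

Apply the second part of Lemma \ref{bdd} to $g_j$ and to $g_j^{-1}$. It shows that $U$ and $V$ are bounded. Hence $W=U+V\circ g+\Phi$ is bounded, $g\in W^{1,\infty}\cap W^{2,2}$ and $p\in W^{1,2}$. By Lemma \ref{reg}, $g$ is smooth. It is a homeomorphism with Jacobian $1$, so $g\in\D$.
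\end{proof}

\section{Proof of the theorems}

{\em Proof of Theorem \ref{T3}.} The estimate is Lemma \ref{grad} with $\Phi=0$. If $f$ is an entire injective solution with the stated growth, the maps $R^{-1}f(Rx)$ have uniformly bounded energy on $B_1$ for large $R$. By Lemmas \ref{grad} and \ref{reg}, their second derivatives are uniformly bounded on $B_{1/4}$. So $|D^2f|\le C/R$ on $B_{R/4}$, and $f$ is affine. \hfill$\Box$\medskip

{\em Proof of Theorem \ref{T2}.} We approximate $f$ by smooth minimizers with potentials. Fix a compact set $K\subset\Omega$. Choose a smooth function $\chi\ge0$ on $T$ whose zero set is $K$, and a smooth function $\Phi_0\ge0$ on $T\times T$ whose zero set is the graph of $f$. After multiplying $\Phi_0$ by a small constant, we have $|\nabla\Phi_0|\le\mu$ with $\mu^2\overline E(f)\le1$. Let $g_k\in\D$ be the minimizer given by Theorem \ref{torus} for
\[
\Phi_k(x,y)=(1+k\chi(x))\,\Phi_0(x,y).
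\]
Compare $g_k$ with a sequence in $\D$ that converges uniformly to $f$ and whose energies tend to $\overline E(f)$. Since $\Phi_k$ vanishes on the graph of $f$,
\[
E(g_k)+\int_T(1+k\chi)\,\Phi_0(x,g_k(x))\,dx\le\overline E(f).
\]
A subsequence of $g_k$ converges uniformly to a map $g$, and
\[
\int_T\chi\,\Phi_0(x,g(x))\,dx=0,\qquad
\overline E(g)+\int_T\Phi_0(x,g(x))\,dx\le\overline E(f).
\]
The first relation says that $g=f$ on $T\setminus K$. Hence $\overline E(f)\le\overline E(g)$, and the second relation forces $g=f$ everywhere.

On the interior of $K$ the maps $g_k$ solve (\ref{ELF}) with the fixed potential $\Phi_0$. Take a small disc of radius $R$ there, lift $g_k$ to $\R^2$, and rescale domain and target by $1/R$. The energy bound becomes $E_0=\overline E(f)/R^2$ and the bound for $\nabla\Phi_0$ becomes $R\mu$. So Lemma \ref{grad} applies uniformly in $k$. By Lemma \ref{reg}, the subsequence converges to $f$ smoothly on compact subsets of the interior of $K$.

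Since $\Phi_0\ge0$ vanishes on the graph of $f$, so does $\nabla\Phi_0$. Passing to the limit in (\ref{ELF}), we see that the form $\rho$ of $f$ has integral zero on every closed curve in the interior of $K$. As $K$ was arbitrary, $f$ is smooth in $\Omega$ and $\rho=dp$ there. This is (\ref{EL}). Analyticity follows from Lemma \ref{reg}, and $f$ is a homeomorphism with Jacobian $1$. \hfill$\Box$\medskip

{\em Proof of Theorem \ref{T1}.} Since $\overline\Omega$ is a closed disc, $f_0$ extends to a diffeomorphism of $\R^2$ that is the identity outside a compact set. The form $(\det Df_0-1)\,dx_1\wedge dx_2$ has integral zero, so it has a compactly supported primitive. This primitive is closed, hence exact, on $\overline\Omega$, and we can modify it to vanish there. Moser's method then makes the extension area-preserving without changing it on $\overline\Omega$. Identifying the sides of a large square, we regard $f_0$ as an element of $\D$.

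By the remarks after Lemma \ref{cont}, $\overline E$ has a minimizer $f$ among the maps equal to $f_0$ on $T\setminus\Omega$. It is a $W^{1,2}$ homeomorphism that maps $\overline\Omega$ onto $f_0(\overline\Omega)$. By Theorem \ref{T2} it is an analytic solution in $\Omega$.

Let $g$ be a smooth area-preserving embedding of $\overline\Omega$ with the same boundary values, extended by $f_0$ to $T$. We check that $\overline E(g)\le E(g)$. The diffeomorphism $\phi=f_0^{-1}\circ g$ of $\overline\Omega$ fixes the boundary pointwise. Choose collar coordinates $(\tau,r)\in S^1\times[0,\epsilon)$ in which the area form is $d\tau\wedge dr$, and write $\phi(\tau,r)=(\tau',r')$. Near the boundary, $\phi$ has a generating function $S(\tau,r')$:
\[
r=r'+\partial_\tau S,\qquad\tau'=\tau+\partial_{r'}S,\qquad S=O(r'^2).
\]
Replace $S$ by $\zeta(r'/\delta)S$, where $\zeta$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. The second derivatives remain bounded, and the mixed one is $O(\delta)$ for $r'\le\delta$. For small $\delta$ we obtain area-preserving diffeomorphisms $\phi_\delta$ with uniformly bounded derivatives. They equal the identity near the boundary, and equal $\phi$ outside a collar of width $O(\delta)$. Thus $f_0\circ\phi_\delta\in\D$ converges to $g$ uniformly and in $W^{1,2}$.

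It follows that $E(f)\le\overline E(f)\le\overline E(g)\le E(g)$ on $T$. Since $f=g$ outside $\Omega$, the inequality $E(f)\le E(g)$ also holds on $\Omega$. \hfill$\Box$

\end{document}
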